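# Round 2-handle cobordisms need two layers and essential tori

Claude

*Autonomous unpublished manuscript*

**Abstract.** Baykur and Sunukjian proved that homeomorphic closed simply connected 4-manifolds are joined by a cobordism made of round 2-handles, and hence by a sequence of torus surgeries. We determine the sharp form of this theorem. Two layers of simultaneous surgeries always suffice. One layer does not, even for an exotic pair. Surgeries on null-homologous tori do not suffice in any number, which answers a problem of Stern. The obstruction is that degree-zero Donaldson invariants modulo 2 are unchanged by surgery on null-homologous tori.

## 1. Introduction

Unless stated otherwise, 4-manifolds are smooth, closed, connected and oriented. We write $\mathbb F=\mathbb Z/2$.

A *torus surgery*, or logarithmic transform, removes a neighbourhood $T^2\times D^2$ of a square-zero torus and glues it back by any boundary diffeomorphism. The result is determined by the *slope*, the primitive class in $H_1(T^3;\mathbb Z)$ that bounds a disc after regluing. Torus surgery preserves the Euler characteristic $\chi$ and the signature $\sigma$.

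A *link surgery* is a simultaneous surgery on finitely many disjoint tori. Attaching a 5-dimensional round 2-handle $S^1\times D^2\times D^2$ performs a torus surgery. A *layer* is a collection of round 2-handles attached simultaneously along disjoint tori, so a layer performs a link surgery.

### Previous results

Iwase [I] proved that every simply connected 4-manifold is obtained by link surgery from a connected sum of copies of $\mathbb{CP}^2$, $\overline{\mathbb{CP}}{}^2$ and $S^1\times S^3$. Baykur and Sunukjian [BS] proved that two 4-manifolds with the same $\chi$ and $\sigma$, one of them simply connected, are joined by a cobordism of round 2-handles. This solved Problems 12 and 15 of Stern [S]. Two refinements remained open for homeomorphic simply connected manifolds.

* **Can the surgeries be made simultaneous?** This is condition (1′), proposed in [BS, §3.2]. Related questions appear in [FS4, §9] and [L].
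* **Can the tori be taken null-homologous?** Such tori account for knot surgery [FS3] and for many exotic rational surfaces [FS4]. Stern [S, Problem 13] asked whether a logarithmic transform on an essential torus can be obtained by a sequence of logarithmic transforms on null-homologous tori. He expected a negative answer.

The earlier obstructions that I know are homological, such as those in [S] and [AY], and they do not separate homeomorphic manifolds.

### Results

**Theorem A.**

1. *Any two 4-manifolds with the same $\chi$ and $\sigma$, whatever their fundamental groups, are joined by a cobordism consisting of two layers of round 2-handles.*
2. *The number two is optimal, even for exotic pairs. There is a simply connected 4-manifold $Z$ such that, for every $k\ge1$, the manifolds*
$$K3\,\#\,k\overline{\mathbb{CP}}{}^2\qquad\text{and}\qquad Z\,\#\,(k+3)\overline{\mathbb{CP}}{}^2$$
*are homeomorphic but are not related by any link surgery. No restriction is placed on the number of tori, their homology classes or their slopes.*
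3. *Essential tori are unavoidable. For odd $n\ge3$, the elliptic surface $E(n)$ and its multiplicity-two logarithmic transform $E(n)_2$ are homeomorphic, but neither is obtained from the other by a sequence of surgeries on null-homologous tori. The same holds for $K3\,\#\,k\overline{\mathbb{CP}}{}^2$ and $3\mathbb{CP}^2\,\#\,(19+k)\overline{\mathbb{CP}}{}^2$, for $k\geq 1$.*

Part (1) is implicit in the arguments of [I] and [BS], and we include a short proof. Parts (2) and (3) are new and answer both questions negatively. In (3) the intermediate manifolds are arbitrary, and each torus need only be null-homologous mod 2 in the manifold in which it is surgered.

To state the obstruction, call $X$ *admissible* if
$$H_1(X;\mathbb F)=0,\qquad b^+(X)\ge3\text{ is odd},\qquad b^+(X)\not\equiv7\pmod 8 .$$
Put $\kappa=\frac38(1+b^+)$. The last condition says that $\kappa\notin\mathbb Z$.

For $w\in H^2(X;\mathbb F)$, consider the $SO(3)$-bundle with $w_2=w$ and $p_1=-4\kappa$, if it exists. Its anti-self-dual moduli space has dimension zero. No flat connections occur in its compactification, since $\kappa\notin\mathbb Z$. For a generic metric it is therefore a finite set, whose signed count is the degree-zero Donaldson invariant [DK, §9.1], [KM, §2]. Let $q_X(w)\in\mathbb F$ be this count mod 2. Put $q_X(w)=0$ if the bundle does not exist.

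**Theorem B.** *Let $X$ and $X'$ be admissible. Suppose $X'$ is obtained from $X$ by a finite sequence of link surgeries in which every torus is null-homologous mod 2. Then some isomorphism $H^2(X;\mathbb F)\to H^2(X';\mathbb F)$ carries $q_X$ to $q_{X'}$.*

To handle arbitrary tori in Theorem A(2), we construct a manifold that has no essential ones.

**Theorem C.** *There is an irreducible simply connected 4-manifold $Z$ with $b^+=3$ and $b^-=16$ such that, for every $m\ge0$:*

* *every square-zero torus in $Z\,\#\,m\overline{\mathbb{CP}}{}^2$ is null-homologous;*
* *the function $q$ of $Z\,\#\,m\overline{\mathbb{CP}}{}^2$ vanishes identically.*

In particular, $Z$ contains no square-zero torus with simply connected complement. It is thus an example of the kind sought in the smooth case of [S, Problem 7].

The proof of Theorem B uses the picture of Gompf and Mrowka [GM], in which the instantons on a torus exterior trace out a curve in the character variety of $T^3$. Ma [Ma] uses the same picture for the Furuta–Ohta invariant. The analysis we need is published and is stated in §4.1. The new step is the parity argument of §4.4.

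## 2. Two layers suffice

We first prove a local statement that goes back to Iwase.

**Lemma 2.1.** *Let $Y$ be obtained from $X$ by surgery on a framed circle $\gamma$. Then $Y\,\#\,(S^1\times S^3)$ is obtained from $X$ by attaching a round 2-handle along a null-homologous torus in a neighbourhood of $\gamma$.*

*Proof.* Write the framed neighbourhood as $S^1\times D^3$. Let $U\subset\operatorname{int}D^3$ be an unknot, and put $G=D^3\setminus\nu U$. Attach a round 2-handle along $S^1\times U$ with slope $S^1\times\mathrm{pt}$. This replaces $S^1\times D^3$ by
$$(S^1\times G)\cup(D^2\times\partial\nu U).$$
Now $G$ is a collar $S^2\times I$ of $\partial D^3$ with a 1-handle attached to its inner boundary. Without the 1-handle, the displayed construction gives $D^2\times S^2$, which is surgery on $\gamma$. The 1-handle replaces two 4-balls by $I\times S^3$, which adds a summand $S^1\times S^3$. ∎

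*Proof of Theorem A(1).* Since $\sigma(X)=\sigma(X')$, there is an oriented cobordism from $X$ to $X'$ without 0- or 5-handles. A 1-handle has the same effect on the boundary as a trivially attached 3-handle, and dually for 4-handles. So we may choose a cobordism with only 2- and 3-handles, attached in that order. Since $\chi(X)=\chi(X')$, there is the same number $l$ of each.

The middle level $Y$ is obtained from each of $X$ and $X'$ by surgery on $l$ disjoint circles. By Lemma 2.1, one layer leads from each of them to $Y\,\#\,l(S^1\times S^3)$. A round 2-handle turned upside down is again a round 2-handle, so these two layers form the required cobordism. ∎

## 3. Reduction of Theorem B to a single torus

In this section homology has coefficients in $\mathbb F$. Let $E$ be the exterior of disjoint square-zero tori $T_1,\dots,T_n\subset X$. There is an exact sequence
$$H_2(X)\longrightarrow\mathbb F^n\longrightarrow H_1(E)\longrightarrow H_1(X)\longrightarrow0 .$$
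The first map records intersection numbers with the $T_i$. The second sends the standard basis to the meridians $\mu_i$. Hence
$$\text{all }[T_i]\text{ vanish}\iff\dim H_1(E)=\dim H_1(X)+n.\tag{3.1}$$

Filling $E$ along slopes $s_1,\dots,s_n$ gives a manifold with first homology $H_1(E)/\langle s_1,\dots,s_n\rangle$. So a link surgery on tori that are null-homologous mod 2 cannot decrease $\dim H_1$.

In Theorem B both ends of the sequence have $H_1=0$. All intermediate manifolds therefore have $H_1=0$ too. They are admissible, because $\chi$ and $\sigma$ are preserved. It thus suffices to treat one link surgery.

In that case $\dim H_1(E)=n$. Call an $n$-tuple of slopes, one on each boundary component, *good* if its classes form a basis of $H_1(E)$. The meridians $(\mu_i)$ and the surgery slopes $(s_i)$ are both good. Every good tuple gives an admissible filling, and by (3.1) its core tori are null-homologous mod 2.

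**Lemma 3.1.** *Any two good tuples $(\mu_i)$ and $(s_i)$ are joined by a chain of good tuples in which consecutive tuples differ in one entry.*

*Proof.* We induct on the size of $J=\{i:s_i\ne\mu_i\}$, which we may assume is nonempty. Write $[s_i]=\sum_j a_{ij}[\mu_j]$. The $J\times J$ block of $(a_{ij})$ is invertible. So the directed graph on $J$ with an edge $i\to j$ whenever $a_{ij}=1$ contains a directed cycle.

Take a shortest cycle and label it $1\to2\to\dots\to m\to1$. By minimality there are no other edges among these vertices. We will change only the first $m$ entries, so we may work modulo the span of the $[\mu_j]$ with $j>m$. Then $[s_i]=[\mu_{i+1}]$ for $i<m$, and $[s_m]=[\mu_1]$.

For $i<m$, the class $\mu_i+s_i$ is nonzero mod 2 on the $i$-th boundary component. Choose a slope $t_i$ congruent to it mod 2. Make the following replacements one entry at a time, in the order listed:

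1. replace $\mu_1,\dots,\mu_{m-1}$ by $t_1,\dots,t_{m-1}$;
2. replace $\mu_m$ by $s_m$;
3. replace $t_1,\dots,t_{m-1}$ by $s_1,\dots,s_{m-1}$.

During step 1 the matrix of classes is unitriangular. After step 2 and $k\geq0$ replacements of step 3, the classes are
$$\mu_2,\dots,\mu_{k+1},\quad \mu_{k+1}+\mu_{k+2},\dots,\mu_{m-1}+\mu_m,\quad\mu_1 ,$$
and these form a basis. The final tuple agrees with $(s_i)$ in more entries than $(\mu_i)$ did, so induction applies. ∎

It remains to prove Theorem B for a single torus.

## 4. The parity theorem for a single torus

Let $X=E\cup N$ and $X'=E\cup N'$ be admissible. Here $N$ and $N'$ are copies of $T^2\times D^2$, attached along slopes $s$ and $s'\neq\pm s$, and their cores are null-homologous mod 2. By §3, $H_1(E;\mathbb F)=\mathbb F$ and each slope generates it. Thus
$$[s]=[s']\in H_1(E;\mathbb F).\tag{4.1}$$

The kernel of the restriction $H^2(X;\mathbb F)\to H^2(E;\mathbb F)$ is generated by the Poincaré dual of the core torus, so restriction is injective. Every class in $H^2(X;\mathbb F)$ vanishes on $N$. By Mayer–Vietoris, the image of restriction is therefore the kernel of $H^2(E;\mathbb F)\to H^2(\partial E;\mathbb F)$. The same holds for $X'$. This gives an isomorphism $w\mapsto w'$, characterized by $w|_E=w'|_E$.

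A bundle $P\to X$ with $w_2=w$ is trivial over $N$. Extending $P|_E$ trivially over $N'$ gives a bundle with $w_2=w'$ and the same $p_1$. So the bundles defining $q_X(w)$ and $q_{X'}(w')$ either both exist or both fail to exist. Assume they exist. We must show that $q_X(w)=q_{X'}(w')$.

### 4.1 Analytic input

Fix a flat metric on $T^3$. For a compact 4-manifold $V$ with boundary $T^3$, let $\widehat V=V\cup([0,\infty)\times T^3)$. We consider $SO(3)$-bundles that are trivial over the end.

An *instanton* is a finite-energy anti-self-dual connection, taken modulo all bundle automorphisms. Energy is normalized to equal $-p_1/4$ on a closed manifold. For a flat connection $\Gamma$ on $T^3$, put $h^i(\Gamma)=\dim H^i(T^3;\operatorname{ad}\Gamma)$.

We use four standard results.

**(I) Limits** [MMR, Chs. 4–5]. Every instanton on $\widehat V$ converges along the end to a flat connection $\Gamma$. Fix a centre manifold for the Chern–Simons gradient flow at $\Gamma$. This is a submanifold of the Coulomb slice, tangent to $H^1(T^3;\operatorname{ad}\Gamma)$, and invariant under $\operatorname{Stab}\Gamma$ and locally under the flow. In a suitable gauge, the instanton is exponentially close to a flow line in the centre manifold that converges to $\Gamma$.

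**(II) Generic metrics** [MMR, Chs. 7–9]. Let $S$ be an invariant submanifold of the centre manifold consisting of convergent flow lines. For a generic metric that is a product on the end, the instantons of energy $e$ with holonomy $SO(3)$ that are asymptotic to $S$ form a manifold of dimension
$$8e-\tfrac32\bigl(\chi(V)+\sigma(V)\bigr)-\tfrac12\bigl(h^0(\Gamma)+h^1(\Gamma)\bigr)+\dim S.\tag{4.2}$$
The asymptotic map is $C^1$ and can be made transverse to any finite collection of invariant submanifolds. The general dimension formula also contains a $\rho$-invariant. It vanishes here, because $x\mapsto-x$ reverses the orientation of $T^3$ and preserves $\Gamma$ up to gauge.

**(III) Compactness** [MMR, Ch. 6], [T]. Consider a sequence of instantons of fixed energy, either on $\widehat V$ or on a closed manifold with a neck $[-R,R]\times T^3$ where $R\to\infty$. A subsequence converges to a broken solution of the same total energy. This consists of instantons on the pieces, instantons on $\mathbb R\times T^3$, and bubbles. Suppose the cylinders and bubbles carry no energy. Then in the first case the subsequence converges in the moduli space, and in the second case the two pieces have the same flat limit.

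**(IV) Gluing** [Mr], [T]; see [GM, Part II] for $T^3$. Let $A_1,A_2$ be unobstructed instantons on the two sides of a neck, with a common limit $\Gamma$ at which the Chern–Simons functional is Morse–Bott. Suppose that $A_1$ has trivial stabilizer and that the two limit maps are transverse. For long necks, the instantons near this broken solution are regular. They are parametrized by the fibre product of the two moduli spaces over the flat connections, together with a gluing parameter in $\operatorname{Stab}\Gamma/\operatorname{Stab}A_2$.

### 4.2 The moduli space of the exterior

A flat connection on the trivial $SO(3)$-bundle over $T^3$ lifts to $SU(2)$. Its holonomies are therefore rotations about a common axis, through angles $2\pi v(\gamma)$ for some $v\in H^1(T^3;\mathbb R/\mathbb Z)$. So these flat connections form the space
$$\mathcal R=H^1(T^3;\mathbb R/\mathbb Z)/\pm1 .$$
Let $\mathcal R^*\subset\mathcal R$ be the smooth 3-manifold on which $2v\ne0$. For a slope $s$, let $\mathcal R_s\subset\mathcal R^*$ be the surface on which $v(s)=0$.

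Let $M$ be the moduli space of instantons of energy $\kappa$ on $P|_E$ over $\widehat E$. Let $r:M\to\mathcal R$ be the limit map.

**Proposition 4.1.** *For a generic metric on $\widehat E$:*

* *(a) there are no instantons of energy $\kappa-j$ for any integer $j\ge1$;*
* *(b) $M$ is a compact 1-manifold without boundary;*
* *(c) $r$ maps $M$ into $\mathcal R^*$, is transverse to $\mathcal R_s$ and $\mathcal R_{s'}$, and misses $\mathcal R_s\cap\mathcal R_{s'}$.*

*Proof.* Consider instantons of energy $\kappa-j$, where $j\ge0$ is an integer. None is flat, since $\kappa\notin\mathbb Z$.

*Step 1: reducibles.* Suppose the holonomy of a non-flat instanton is not $SO(3)$. Then it lies in $O(2)$, and the associated vector bundle splits as $\lambda\oplus W$ for a real line bundle $\lambda$. The curvature is a nonzero anti-self-dual $L^2$ harmonic form with coefficients in $\lambda$. Its class is a fixed multiple of the twisted Euler class of $W$, so it lies in a countable set. The usual period argument excludes all these classes for generic metrics, provided $b^+(E;\lambda)>0$. See [DK, §4.3], and [KM, §2] for twisted coefficients.

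If $\lambda$ is trivial, then $b^+(E)\ge b^+(X)-1>0$.

Otherwise $\lambda$ is nontrivial on the meridian, so $H^*(\partial E;\lambda)=0$. The form on $H^2(E;\lambda)$ is then nondegenerate. Its rank is at least $\chi(E)=\chi(X)$, since the twisted $H^0$ and $H^4$ vanish. The double cover of $E$ defined by $\lambda$ extends to a cover of $X$ branched along a square-zero torus, and this branched cover has signature $2\sigma(X)$. Hence $\sigma(E;\lambda)=\sigma(X)$, and
$$b^+(E;\lambda)\ge\tfrac12\bigl(\chi(X)+\sigma(X)\bigr)=1+b^+(X)>0 .$$
So, generically, all the instantons under consideration have holonomy $SO(3)$.

*Step 2: nontrivial limits.* Note that $\frac32(\chi(E)+\sigma(E))=8\kappa$. If $v\ne0$, then $\operatorname{ad}\Gamma$ is the sum of a trivial real line bundle and a nontrivial flat complex line bundle. The latter has no cohomology on $T^3$, so $h^0=1$ and $h^1=3$.

The nearby flat connections form a 3-dimensional centre manifold, and $\Gamma$ is Morse–Bott. By (4.2), the instantons with such limits form a manifold of dimension
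$$-8j-2+3=1-8j.$$

*Step 3: the trivial limit.* Here $h^0=3$ and $h^1=9$. As in [GM], the constant connections $\sum B_i\,dx_i$, written in an orthonormal coframe, form a centre manifold. Up to sign, the flow on it is
$$\dot B_1=[B_2,B_3],\qquad \dot B_2=[B_3,B_1],\qquad \dot B_3=[B_1,B_2].$$
It follows that $\frac d{dt}\langle B_i,B_k\rangle=2\delta_{ik}\langle B_1,[B_2,B_3]\rangle$. So the trace-free part of the Gram matrix is constant.

A flow line converging to $0$ therefore has scalar Gram matrix. It is either $0$ itself or lies in the 4-dimensional cone $\mathbb R_{>0}\cdot O(3)$. By (4.2), the corresponding instantons form manifolds of dimension at most $-8j-6+4<0$. So there are none.

*Step 4: conclusion.* Steps 1–3 prove (a) and show that $M$ is a 1-manifold without boundary. Transversality gives (c), since the points with $2v=0$ have codimension 3 and $\mathcal R_s\cap\mathcal R_{s'}$ has codimension 2.

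The moduli space of flat $SU(2)$-connections on $T^3$ is connected, so their Chern–Simons invariants vanish mod $\mathbb Z$. Instantons on the trivial bundle over $\mathbb R\times T^3$ thus have integer energy, as do bubbles. If a sequence in $M$ lost energy, its limit on $\widehat E$ would contradict (a). So $M$ is compact by (III). ∎

### 4.3 Filling in the torus

**Proposition 4.2.** *We have $q_X(w)\equiv\#r^{-1}(\mathcal R_s)$ and $q_{X'}(w')\equiv\#r^{-1}(\mathcal R_{s'})\pmod 2$.*

*Proof.* By symmetry it suffices to treat $X$. Stretch the neck between $E$ and $N$, and take a broken limit of instantons of energy $\kappa$.

The bundle is trivial over $N$, so every piece other than $\widehat E$ carries integer energy. By Proposition 4.1(a), all the energy stays on $\widehat E$. The limit therefore consists of some $A\in M$ and a flat connection on $N$ extending $r(A)$. Such an extension exists exactly when $r(A)\in\mathcal R_s$, and it is then unique. The same argument shows that, for long necks, $X$ has no instantons with $w_2=w$ and energy $\kappa-j$ for $j\ge1$.

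Conversely, let $r(A)\in\mathcal R_s$, and let $B$ be the flat extension over $N$. We check the hypotheses of (IV).

* The limit is Morse–Bott by Step 2 above, and $A$ is unobstructed with trivial stabilizer.
* $B$ is unobstructed, because $H^2(N,\partial N;\operatorname{ad}B)\to H^2(N;\operatorname{ad}B)$ is zero. Indeed, the complex summand has no cohomology, and the intersection form of $T^2\times D^2$ vanishes.
* Restriction embeds the nearby flat connections on $N$ as an open subset of $\mathcal R_s$, and $r$ is transverse to $\mathcal R_s$.
* Since $2v\ne0$, both $B$ and its limit have stabilizer $SO(2)$. So there is no gluing parameter.

Thus $A$ gives exactly one regular instanton on $X$. Its bundle has $p_1=-4\kappa$. Its second Stiefel–Whitney class restricts to $w|_E$, and so equals $w$. The bundle is therefore $P$.

For long necks, the moduli space on $X$ is thus regular, has no lower strata, and is in bijection with $r^{-1}(\mathcal R_s)$. ∎

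### 4.4 The parity argument

We construct a real function on $M$ that changes sign exactly at the points counted in Proposition 4.2.

Identify $\partial E$ with the torus at infinity, and represent $s,s'$ by loops based at a point $x\in\partial E$. By (4.1), there are a compact connected surface $\Sigma$, possibly nonorientable, and a map $\Sigma\to E$ sending the two boundary circles of $\Sigma$ to $s$ and $s'$. The pullback of $P$ is trivial, since $\Sigma$ is homotopy equivalent to a graph. Fix a trivialization.

Represent a point of $M$ by a connection $A$ converging exponentially to a flat connection $\Gamma$. In the fixed trivialization, parallel transport of $\Gamma$ along $s$ is a path in $SO(3)$ from the identity to the holonomy. It therefore determines a lift $h$ of that holonomy to the double cover of $\operatorname{Aut}(P_x)$, which we view as the unit quaternions. Define $h'$ in the same way using $s'$, and set
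$$\Phi(A)=\langle\operatorname{Im}h,\operatorname{Im}h'\rangle\in\mathbb R .$$

*The function $\Phi$ is gauge invariant.* A gauge transformation $u$ between two such representatives has a limit at infinity. In the fixed trivialization it gives a map $\Sigma\to SO(3)$, and hence a homomorphism
$$\varepsilon:H_1(\Sigma;\mathbb F)\to\pi_1SO(3)=\{\pm1\}.$$
The effect of $u$ is to conjugate both $h$ and $h'$ by $u(x)$, and to multiply them by $\varepsilon(s)$ and $\varepsilon(s')$ respectively. The two boundary circles are homologous mod 2 in $\Sigma$, so $\varepsilon(s)\varepsilon(s')=1$. Hence $\Phi$ is a well-defined function on $M$.

*The zeros of $\Phi$.* The two holonomies have a common axis. So, locally on $M$,
$$h=\cos\pi a+\mathbf n\sin\pi a,\qquad h'=\cos\pi a'+\mathbf n\sin\pi a',$$
where $\mathbf n$ is a unit imaginary quaternion and $a,a'$ are $C^1$ real lifts of $v(s),v(s')$. Thus
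$$\Phi=\sin\pi a\,\sin\pi a' .$$
By Proposition 4.1(c), the zero set of $\Phi$ is the disjoint union $r^{-1}(\mathcal R_s)\sqcup r^{-1}(\mathcal R_{s'})$, and every zero is simple.

A function with only simple zeros on a closed 1-manifold has an even number of zeros. By Proposition 4.2, $q_X(w)=q_{X'}(w')$. Together with §3, this proves Theorem B. ∎

## 5. Null-homologous tori do not suffice

We use the structure theorem of Kronheimer and Mrowka [KM, Theorem 1.7]. Let $X$ be simply connected and of simple type, with $b^+\geq3$ odd and intersection form $Q$. Its Donaldson series has the form
$$\mathbf D_X=e^{Q/2}\sum_K a_Ke^{K},$$
summed over finitely many *basic classes* $K$. If $w$ is an integral class with $w^2\equiv-\frac32(1+b^+)\pmod4$, then the degree-zero invariant of $w$ is
$$\pm\sum_K(-1)^{(w^2+K\cdot w)/2}a_K.\tag{5.1}$$
For other $w$, the bundle defining $q_X(w)$ does not exist. The adjunction inequality in the same theorem gives $K\cdot T=0$ for every basic class $K$ and every square-zero torus $T$.

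The manifolds below are of simple type. Blowing up multiplies $\sum a_Ke^K$ by $\cosh e$, where $e$ is the exceptional class [FS1]. By [FS2], with $F$ the fibre class,
$$\mathbf D_{E(n)}=e^{Q/2}\sinh^{n-2}F,\qquad \mathbf D_{E(n)_2}=e^{Q/2}\,2\cosh f\,\sinh^{n-2}F .$$
Here $f$ is the class of the multiple fibre of $E(n)_2$, so $F=2f$ there.

*Proof of Theorem A(3).* Let $n\ge3$ be odd. The surfaces $E(n)$ and $E(n)_2$ are simply connected and have the same $\chi$. Both have signature $-8n$, so their forms are odd by Rokhlin's theorem. They are therefore homeomorphic [F]. They are admissible because $b^+=2n-1\equiv1\pmod 4$.

The basic classes of $E(n)$ are $(n-2-2j)F$, with coefficients $2^{2-n}(-1)^j\binom{n-2}j$. Let $w$ be the sum of a section and a fibre. Then $w\cdot F=1$ and $w^2=2-n\equiv-3n\pmod4$. So (5.1) equals
$$\pm2^{2-n}\sum_j\binom{n-2}j=\pm1,$$
and $q_{E(n)}\ne0$.

The basic classes of $E(n)_2$ are $\pm f+(n-2-2j)F$, with the same coefficients. Changing $j$ changes the class by a multiple of $4f$, which does not affect the sign in (5.1). For every $w$, the sum is therefore a multiple of $\sum_j(-1)^j\binom{n-2}j=0$. So $q_{E(n)_2}=0$.

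For $K3\,\#\,k\overline{\mathbb{CP}}{}^2$, take $w\in H^2(K3;\mathbb Z)$ with $w^2=-2$. Since $K3=E(2)$, formula (5.1) gives $\pm1$. Hence
$$q_{K3\#k\overline{\mathbb{CP}}{}^2}\neq0.\tag{5.2}$$
For $k\ge1$ this manifold is homeomorphic to $3\mathbb{CP}^2\,\#\,(19+k)\overline{\mathbb{CP}}{}^2$, whose Donaldson invariants vanish by the connected sum theorem [DK, §9.3].

Theorem B now applies to each pair, in either direction. ∎

## 6. One layer does not suffice

We build $Z$ so that its basic classes span a maximal positive definite subspace. The construction combines two known ideas: working in three disjoint regions of $K3$ [GM], and forming a chain for rational blowdown from a section and nodal fibres [P].

Call an immersed sphere *nodal* if its homology class has square zero and it has exactly one double point, which is positive.

**Lemma 6.1.** *The K3 surface contains three pairwise disjoint configurations, indexed by $i=1,2,3$. The $i$-th consists of*

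* *a linear chain $S_i,u_i,v_i$ of embedded $(-2)$-spheres, and*
* *three disjoint nodal spheres $N_{i1},N_{i2},N_{i3}$, each meeting $S_i$ transversely once and missing $u_i\cup v_i$.*

*Proof.* Let $\alpha_1,\alpha_2$ be the two coordinate curves of $T^2$, and let $a,b$ be the corresponding right-handed Dehn twists. The matrices $a^3b$ and $b^3a$ have trace $-1$, so $(a^3b)^3=(b^3a)^3=1$ in $SL_2(\mathbb Z)$.

Write $S^2=D_1\cup A\cup D_2$, with $A$ an annulus. Form the genus-one Lefschetz fibration with section that has monodromy word $(a^3b)^3$ over $D_1$, has word $(b^3a)^3$ over $D_2$, and is $T^2\times A$ over $A$. Take the section to be $\{0\}\times A$ over $A$. There are 24 singular fibres, so the total space is $K3$ and the section has square $-2$ [GS, Chs. 3 and 8].

The critical values in $D_i$ are joined to $\partial D_i$ by disjoint arcs. They fall into three *blocks*, each of three consecutive values with vanishing cycle $\alpha_i$, and three *single* values with vanishing cycle $\alpha_{3-i}$.

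Choose parallel transport tangent to the section. Then all thimbles miss the section. A nonseparating curve in $T^2\setminus\{0\}$ is determined up to isotopy by its homology class. So a thimble may be made to end on any prescribed parallel copy of its vanishing cycle that avoids $0$.

For $i=1,2$, choose four disjoint straight parallel copies $c_{i0},\dots,c_{i3}$ of $\alpha_i$ that avoid $0$.

*The nodal spheres for $i=1,2$.* Consider the three disjoint tori $c_{il}\times\partial D_i$, for $l=1,2,3$. The first block of $D_i$ supplies three disjoint thimbles, one ending on each torus. Each thimble has framing $-1$ relative to the fibre. The framing induced by the torus agrees with the fibre framing, so each torus with its thimble has a fishtail neighbourhood. Compressing the torus along the thimble gives a nodal sphere $N_{il}$.

*The chains for $i=1,2$.* Take one single value in $D_i$ and the three values $y_1,y_2,y_3$ of the second block of $D_{3-i}$. All four have vanishing cycle $\alpha_{3-i}$.

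Join the single value to $y_1$ by their two vanishing arcs and an arc across $A$, choosing the two arcs across $A$ (for $i=1,2$) to be disjoint. Let $S_i$ be the union of the two thimbles and the product of $c_{3-i,0}$ with the arc in $A$. Let $u_i$ and $v_i$ be the matching spheres over consecutive arcs from $y_1$ to $y_2$ and from $y_2$ to $y_3$, drawn within that block.

Each of these spheres is made of two thimbles, so it has square $-2$. Consecutive spheres meet transversely at their common critical point, and there are no other intersections among them.

Over $\partial D_i$, the sphere $S_i$ meets each $N_{il}$ once, because $c_{3-i,0}$ meets $c_{il}$ once. Over $\partial D_{3-i}$ it misses the other configuration, because $c_{3-i,0}$ is disjoint from $c_{3-i,l}$ for $l\geq1$. Everywhere else the first two configurations have disjoint projections to $S^2$.

*The third configuration.* Let $S_3$ be the section. Let $N_{31},N_{32},N_{33}$ be the singular fibres of the third block of $D_2$. Near the third block of $D_1$, deform the fibration, keeping the section, so that the three nodal fibres merge into a fibre of type $I_3$. Let $u_3$ be the component of this fibre that meets the section, and let $v_3$ be another component.

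The first two configurations miss the section and all these fibres. ∎

*Proof of Theorem C.*

**Construction.** Orient the spheres in Lemma 6.1 so that all intersections between distinct spheres are positive. Blow up the double points of $N_{i1}$ and $N_{i2}$, with exceptional classes $e_{i1}$ and $e_{i2}$. The proper transforms are embedded $(-4)$-spheres. Smoothing their intersections with $S_i$ gives an embedded sphere in the class
$$U_i=S_i+N_{i1}+N_{i2}-2e_{i1}-2e_{i2},\qquad U_i^2=-2-4-4+2+2=-6 .$$

We obtain three disjoint chains $(U_i,u_i,v_i)$ in $K3\,\#\,6\overline{\mathbb{CP}}{}^2$, each with squares $(-6,-2,-2)$. This is the configuration $C_4$ of [FS2]. Its boundary is a lens space that bounds a rational ball $B_4$, and $\pi_1(\partial B_4)\to\pi_1(B_4)$ is onto. Let $Z$ be the result of replacing all three copies of $C_4$ by $B_4$. Then
$$b^+(Z)=3,\qquad b^-(Z)=19+6-9=16.$$

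The group $\pi_1(\partial C_4)$ is generated by a meridian of the end sphere $U_i$. The punctured sphere $N_{i3}$ is a null-homotopy of this meridian in the complement of all three chains. By van Kampen's theorem, the complement of each chain and each successive blowdown are simply connected. In particular, $Z$ is simply connected.

**The Donaldson series.** We use [FS2, Theorem 5.1] with $p=4$. Suppose that a simply connected manifold of simple type contains $C_4=(U,u,v)$, and that all its basic classes satisfy
$$K\cdot u=K\cdot v=0,\qquad|K\cdot U|\le4 .$$
Then the rational blowdown has simple type. Its basic classes are the orthogonal projections, away from $H_2(C_4;\mathbb Q)$, of the classes with $|K\cdot U|=4$. Their coefficients are multiplied by $2^3$.

The basic classes of $K3\,\#\,6\overline{\mathbb{CP}}{}^2$ are $\sum_i(\pm e_{i1}\pm e_{i2})$, each with coefficient $2^{-6}$. The hypotheses hold at each of the three blowdowns. At the $i$-th, the surviving classes are those containing $\pm(e_{i1}+e_{i2})$. The projection of $e_{i1}+e_{i2}$ is
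$$K_i=e_{i1}+e_{i2}+\tfrac14(3U_i+2u_i+v_i),$$
and these classes satisfy $K_i\cdot K_j=\delta_{ij}$. Hence
$$\mathbf D_Z=8\,e^{Q/2}\sum_{\pm,\pm,\pm}e^{\pm K_1\pm K_2\pm K_3}.$$

By (5.1), all degree-zero invariants of $Z$ are divisible by 8. Each blow-up multiplies the sum in (5.1) by $0$ or $\pm1$. So $q$ vanishes for every $Z\,\#\,m\overline{\mathbb{CP}}{}^2$.

**Tori.** Let $T$ be a square-zero torus in $Z\,\#\,m\overline{\mathbb{CP}}{}^2$. By the adjunction inequality, $T$ is orthogonal to all the classes
$$\pm K_1\pm K_2\pm K_3\pm e_1\pm\dots\pm e_m,$$
and hence to $K_1$, $K_2$ and $K_3$. These three classes span a positive definite subspace of dimension $3=b^+$, so their orthogonal complement is negative definite. Since $T^2=0$ and $H_2$ is torsion-free, $[T]=0$.

**Irreducibility.** By [FS2, §8], the Seiberg–Witten basic classes of $Z$ are also $\pm K_1\pm K_2\pm K_3$. In any connected sum decomposition of $Z$, one summand therefore has $b^+=0$. If that summand were not a homotopy sphere, the blow-up formula [GS, §2.4] would give two basic classes whose difference has square $-4$. This is impossible, because the $K_i$ span a positive definite subspace. ∎

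*Proof of Theorem A(2).* Let $k\ge1$. The manifolds $X=Z\,\#\,(k+3)\overline{\mathbb{CP}}{}^2$ and $X'=K3\,\#\,k\overline{\mathbb{CP}}{}^2$ are simply connected and have odd forms with $b^+=3$ and $b^-=19+k$. So they are admissible, and they are homeomorphic by [F].

Suppose they were related by a link surgery. The inverse of a link surgery is a link surgery, so we may take the link to lie in $X$. By Theorem C, all its tori are null-homologous and $q_X=0$. Theorem B then gives $q_{X'}=0$, which contradicts (5.2). ∎

**Remark.** Two related questions are not decided here. The first is whether every simply connected 4-manifold is obtained by a single link surgery from a connected sum of copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$. The second is condition (2′) of [BS], which allows essential tori but asks that every intermediate manifold be homeomorphic to the two ends.
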